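\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Sq}{\mathscr{S}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\tC}{\tilde{C}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}

\title{Second order theta divisors and a Tannakian solution\\ of the Prym--Schottky problem}
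\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The square root of a second order theta function on a principally polarized abelian variety of dimension $g$ defines a perverse sheaf, hence a reductive group with a representation. We show that on a general Prym variety there is such a function for which this is a half-spin representation of $\Spin_{4g}$. Conversely, if this representation arises from a normal divisor with trivial stabilizer and $g\geq 6$, then the abelian variety is a Prym variety. This characterizes the Prym locus in every dimension in which it is a proper subvariety of $\mathcal{A}_g$. For Hodge general abelian varieties of large dimension we also prove that in all other cases the group is a full symplectic or orthogonal group.
\end{abstract}

\section{Introduction}

We work over $\CC$. Inside the moduli space $\mathcal{A}_g$ of principally polarized abelian varieties (ppav's), consider the \emph{Prym locus} $\mathcal{P}_g$. This is the closure of the set of Prym varieties of connected \'etale double covers of curves of genus $g+1$. It contains the Jacobians, and also the Prym varieties of double covers with two branch points \cite{Bea77}. It equals $\mathcal{A}_g$ for $g\leq 5$ and has dimension $3g$ for $g\geq 5$. The Prym--Schottky problem asks how to recognize its points when $g\geq 6$. Debarre \cite{Deb90} gave a weak solution in the style of Andreotti and Mayer. Grushevsky and Krichever \cite{GK10} characterized Prym varieties by a pair of quadrisecants of the Kummer variety. We give a characterization by representation theory.

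\textbf{The Tannakian framework.} Under convolution, a semisimple perverse sheaf on an abelian variety generates the category of representations of a reductive group \cite{KW15a}. For the intersection complex of a theta divisor, Kr\"amer and Weissauer conjectured that the group and its defining representation detect Jacobians. Podelski \cite{Pod25}, building on Kr\"amer \cite{Kra21}, proved this for $g\leq5$. He also proved it in every dimension under extra hypotheses on the Gauss map and on two Chern--Mather classes.

For Prym varieties the theta divisor is not a promising object: when $g=4,5$, the general Prym variety is a general ppav, and the group is as large as it can be \cite{KW15b}. We use divisors of second order instead.

Let $(A,\Theta)\in \mathcal{A}_g$ with $\Theta$ symmetric. Call $D\in|2\Theta|$ \emph{admissible} if it is normal and is not invariant under any nonzero translation. Irreducible theta divisors have both properties automatically \cite{EL97}. Let $s\in \HH^0(A,\BO(2\Theta))$ be an equation of $D$. The square roots of $s$ in $\BO(\Theta)$ span a rank one local system $\mathbb{L}_D$ on $A\setminus D$. Put
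\[ \Sq_D:=\mathrm{IC}_A(\mathbb{L}_D)\,. \]
This is the anti-invariant part of the intersection complex of the double cover branched along $D$. We write $G_D$ for its Tannaka group and $\omega_D$ for the corresponding representation. If $D$ is smooth, then $\dim\omega_D=2^g\,g!$.

We call $D$ a \emph{spin divisor} if it is admissible and
\begin{equation}\label{eq:spin}
\mathrm{Lie}\,G_D\simeq \mathfrak{so}_{4g}\,,\qquad \omega_D \text{ is a half-spin representation.}
\end{equation}
Our first result is that such divisors exist. Let $\pi:\tC\to C$ be the \'etale double cover given by a line bundle $\eta$ of order two on a curve of genus $g+1$, and let $(P,\Xi)$ be its Prym variety. The set
\[ \{M\in \Pic^{2g}(\tC)\mid \Nm M=\omega_C\otimes\eta\}=P_\eta^+\sqcup P_\eta^- \]
consists of two translates of $P$. Let $D^\pm$ be the restriction to $P_\eta^\pm$ of the theta divisor $\tilde\Theta$ of $\tC$.

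\begin{maintheorem}\label{thm:prym}
Let $g\geq3$, and suppose that $|\omega_C\otimes\eta|$ is base point free and maps $C$ birationally onto its image. Then any translate of $D^+$ or $D^-$ lying in $|2\Xi|$ is a spin divisor.
\end{maintheorem}

Our main result is the converse. It needs no assumption on $A$, on the Gauss map or on characteristic classes.

\begin{maintheorem}\label{thm:criterion}
Let $(A,\Theta)$ be a ppav of dimension $g\geq 6$. If $|2\Theta|$ contains a spin divisor, then $(A,\Theta)$ is the Prym variety of a double cover of smooth curves which is \'etale or has two branch points.
\end{maintheorem}

Together the two statements solve the Prym--Schottky problem.

\begin{maintheorem}\label{thm:locus}
For all $g\geq 6$ we have
\[ \mathcal{P}_g=\overline{\{(A,\Theta)\in\mathcal{A}_g\mid |2\Theta| \text{ contains a spin divisor}\}}\,. \]
\end{maintheorem}

It is natural to ask which other groups occur. Call $(A,\Theta)$ \emph{Hodge general} if its ring of rational Hodge classes is generated by $\theta=[\Theta]$.

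\begin{maintheorem}\label{thm:big}
Let $(A,\Theta)$ be Hodge general of dimension $g>248$, and let $D\in|2\Theta|$ be admissible. Then either $G_D^\circ$ is $\mathrm{Sp}(\omega_D)$ or $\mathrm{SO}(\omega_D)$, or else $D$ is a spin divisor and $(A,\Theta)$ is a Prym variety.
\end{maintheorem}

The bound on $g$ serves mainly to exclude exceptional groups. We do not know whether it, or the Hodge generality, is needed.

\textbf{The method and earlier work.} For Theorem \ref{thm:criterion} we follow Kr\"amer \cite{Kra21} and Podelski \cite{Pod25} in looking for the curve in the Lagrangian cycle attached to the standard representation. The difficulty is to show that this cycle lies over a curve. We do so by bounding the dimension of a support by a Hodge level. This combines the Hodge cocharacter of Kr\"amer, Lehn and Maculan \cite{KLM} with an $M$-regularity theorem of Pareschi, Popa and Schnell \cite{PPS17}. (Hodge gradings on Tannaka groups have also been applied to summands of theta divisors by Chen \cite{Che26}.) Podelski's generating series for Chern--Mather classes then shows that the curve has twice the minimal class, and an argument of Welters \cite{Wel87} finishes the proof.

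The divisors $D^\pm$ are the first of Kanev's twisted Brill--Noether loci \cite{Kan96}. They are birational to special subvarieties in the sense of \cite{Bea82}. We prove Theorem \ref{thm:prym} by realizing Clifford multiplication as convolution with the Abel--Prym curve. Via $M\mapsto \pi_*M$, the sheaves $\Sq_{D^\pm}$ are closely related to Lysenko's metaplectic theta-sheaf \cite{Lys06}. Theorem \ref{thm:prym} should be compared with his work on Waldspurger periods \cite{Lys}, in which spinor modules play the role of square roots of central $L$-values. We do not use that theory.

Section \ref{sec:tools} collects the tools. Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}, Theorems \ref{thm:prym} and \ref{thm:locus} in Section \ref{sec:prym}, and Theorem \ref{thm:big} in Section \ref{sec:big}.

\section{The Tannakian formalism, conormal geometry and Hodge levels}\label{sec:tools}

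\subsection{The Tannakian formalism}\label{sub:tannaka}
Let $A$ be an abelian variety of dimension $g$. We work with perverse sheaves modulo the negligible ones, that is, those of Euler characteristic zero. A semisimple perverse sheaf $Q$ generates a Tannakian category $\langle Q\rangle$ with reductive group $G$. We use the following facts.

\begin{enumerate}[(T1)]
\item The characters $\chi$ of $\pi_1(A)$ with $\HH^i(A,Q\otimes\chi)\neq0$ for some $i\neq 0$ form a finite union of translates of character groups of proper quotients of $A$. For any other $\chi$, the functor $\omega=\HH^0(A,-\otimes\chi)$ is a fibre functor on $\langle Q\rangle$ \cite{KW15a,Sch15}. We always take $\chi$ unitary.
\item If $Q$ is simple and is not isomorphic to a translate of itself by a nonzero point, then $G^\circ$ acts irreducibly on $\omega(Q)$. For sufficiently divisible $n$, the Tannaka group of $[n]_*Q$ is $G^\circ$ \cite[Sec.~3]{JKLM}.
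\end{enumerate}

\subsection{Lagrangian cycles and their Gauss fibres}
Let $K$ be the function field of $T_0^\vee A$, and $\xi$ the generic covector. For a subvariety $Z\subset A$, let $\Lambda_Z\subset A\times T_0^\vee A$ be its conormal variety. We call $Z$ \emph{clean} if $\Lambda_Z$ dominates $T^\vee_0A$. This happens exactly when $Z$ has finite stabilizer \cite{Wei11}. We write $\cc(Q)$ for the clean part of the characteristic cycle of $Q$.

We identify a clean Lagrangian cycle with its fibre over $\xi$. This is a Galois invariant element of the group ring $\ZZ[A(\overline K)]$, so we can speak of the \emph{points} of the cycle. The points of $\Lambda_Z$ are generic points of $Z$ and have multiplicity one. With this identification, $\cc$ is a homomorphism of $\lambda$-rings and the Adams operations are the maps $[k]_*$ \cite{Kra21}.

For $x\in A(\overline K)$, let $\dim x$ be the dimension of the closure of $x$ in $A$. We call $x$ \emph{constant} if $\dim x=0$. Viewing $x$ as an algebraic function of $\xi$, we get a differential $dx\in (T_0A)^{\otimes2}\otimes\overline K$. It is additive in $x$ and has rank $\dim x$. If $x$ is a point of a Lagrangian cycle, then $dx$ is symmetric. In particular, if $x$ is a point of the conormal variety to a curve, then $dx=v^2$ for a vector $v$ spanning the tangent line at $x$.

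Kr\"amer's microlocalization is a fibre functor graded by the points of the characteristic cycles. Choosing a maximal torus of $G$ which contains the torus defined by this grading, one obtains the following.

\begin{theorem}[{\cite{Kra22}, \cite[Sec.~2]{Kra21}}]\label{thm:micro}
Let $\Gamma\subset A(\overline K)$ be the group generated by the points of $\cc(Q)$. There are a maximal torus $T\subset G$ and a homomorphism $z:X^*(T)\to\Gamma/\Gamma_{\mathrm{tors}}$ with the following property. For every $Q'\in\langle Q\rangle$, the image of $\cc(Q')$ in $\ZZ[\Gamma/\Gamma_{\mathrm{tors}}]$ is $\sum_\mu[z(\mu)]$, where $\mu$ runs through the weights of $\omega(Q')$ with multiplicities.
\end{theorem}

\subsection{Chern--Mather classes}
Let $\HH_{<g}$ be the Pontryagin ring $\bigoplus_j\HH_{2j}(A,\QQ)$ modulo $\HH_{2g}(A,\QQ)$. Let $H$ be the hyperplane class on $\PP T^\vee_0A$. The Chern--Mather class $c_M(\Lambda)\in\HH_{<g}$ has components
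\[ c_{M,j}(\Lambda)=\mathrm{pr}_{A*}(H^{g-1-j}\cap[\PP\Lambda])\in \HH_{2j}(A,\QQ)\,. \]
If $d=\dim Z$, then $c_{M,d}(\Lambda_Z)=[Z]$ and $c_{M,j}(\Lambda_Z)=0$ for $j>d$. For a normal divisor $D$ we have $c_{M,g-2}(\Lambda_D)=[D]^2$, because $H$ restricts to $\BO(D)$ on the smooth locus.

Consider the cycles all of whose components are finite over $\PP T_0^\vee A$. They are stable under products, under $[k]_*$ and under passing to components. On them $c_M$ is a ring homomorphism \cite[Lem.~3.3.1]{Kra21}. If $\Lambda$ is such a cycle and $c_M(\Lambda)=c_0+c_1$, then
\begin{equation}\label{eq:series}
\sum_k c_M(\Alt^k\Lambda)\,x^k=\exp\Big(\sum_{k\geq1}\frac{(-1)^{k-1}}{k}(c_0+k^2c_1)x^k\Big)=(1+x)^{c_0}\exp\Big(\frac{x\,c_1}{(1+x)^2}\Big).
\end{equation}
This is a special case of the generating series in \cite[Sec.~3]{Pod25}. On a ppav we write $\vartheta=\theta^{g-1}/(g-1)!$ for the minimal curve class. Its Pontryagin powers satisfy $\vartheta^j/j!=\theta^{g-j}/(g-j)!$.

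\subsection{The Hodge level}
Suppose that $Q$ is a sum of intersection complexes of rank one local systems with monodromy $\pm1$, and that $G^\circ$ acts irreducibly on each summand. Put $\fg=\mathrm{Lie}\,G$. Every simple object of $\langle Q\rangle$ underlies a polarizable complex Hodge module, which is a summand of a complexified rational one. Its fibre is therefore graded by the Hodge degree $p$.

By \cite[Sec.~1.3 and Sec.~2]{KLM}, the Hodge grading comes from a cocharacter of a Tannaka group of Hodge modules, whose derived Lie algebra is $[\fg,\fg]$. Projecting to the latter, we obtain a semisimple element
\[ h\in[\fg,\fg] \]
which acts on the fibre of each simple object as the Hodge degree plus a constant. The roots take integer values on $h$. For a representation $W$ of $\fg$, define
\begin{itemize}
\item the \emph{level} $\ell(W)$ as the largest eigenvalue of $h$ minus the smallest,
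\item $r(W)$ as the multiplicity of the largest eigenvalue.
\end{itemize}

\begin{proposition}\label{prop:level}
Let $Q'\in\langle Q\rangle$ be simple, with support $Z$ of dimension $d$. Then
\[ d\leq \ell(\omega(Q'))\,, \]
with equality if $Q'$ has generic rank one on $Z$.
\end{proposition}
\begin{proof}
Let $a\leq b$ be the extreme Hodge degrees of the generic variation of Hodge structure on $Z$. The first nonzero step of the Hodge filtration on the $\mathscr{D}$-module is a coherent sheaf $\FF$, torsion free on $Z$. Let $\alpha\in\Pic^0(A)$ be the line bundle of $\chi$. By strictness, the Hodge degrees of $\omega(Q')$ are at most $b+d$, and the piece of degree $b+d$ is $\HH^0(A,\FF\otimes\alpha)$.

By \cite[Lem.~15.1]{PPS17}, the graded pieces of a simple polarizable complex Hodge module of positive Euler characteristic are $M$-regular. A nonzero $M$-regular sheaf is continuously globally generated, so all its twists by $\Pic^0(A)$ have sections \cite{PP03}. Hence the degree $b+d$ occurs. Applying this to the complex conjugates of $Q'$ and $\chi$, we see that the smallest degree is $a$. The level is thus $d+b-a$.
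\end{proof}

\begin{lemma}\label{lem:basic}
Let $g\geq3$, let $D\in|2\Theta|$ be admissible, and put $\fg=\mathrm{Lie}\,G_D$.
\begin{enumerate}[\rm(i)]
\item $\cc(\Sq_D)$ is the sum of $\Lambda_D$ and of conormal varieties to subvarieties of dimension at most $g-3$. No two distinct points of $\Lambda_D$ differ by a constant.
\item $\omega_D$ is self-dual and irreducible under $\fg$, and $\fg$ is semisimple.
\item $\ell(\omega_D)=g$ and $r(\omega_D)=1$.
\item If $D$ is a spin divisor, then $G_D$ is the image of $\Spin_{4g}$ in $\mathrm{GL}(\omega_D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Being connected and normal, $D$ is integral. The local monodromy along $D$ is $-1$, so $\Lambda_D$ has multiplicity one, and the other clean components lie over $\Sing D$. A constant difference between two generic points of $D$ stabilizes $D$.

(ii) All sections of $\BO(2\Theta)$ are even, so $[-1]^*\mathbb{L}_D\simeq\mathbb{L}_D\simeq\mathbb{L}_D^\vee$. This gives self-duality, and (T2) gives irreducibility. The centre of $\fg$ acts by scalars which preserve a nondegenerate bilinear form, so it is zero.

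(iii) The level is given by Proposition \ref{prop:level}. Off $\Sing D$, the sheaf $\FF$ in its proof consists of the anti-invariant top forms on the double cover, so it equals $\BO(\Theta)$ there. Hence $\FF\subset\BO(\Theta)$, and $1\leq r(\omega_D)\leq h^0(\BO(\Theta)\otimes\alpha)=1$.

(iv) The outer automorphism of $\mathfrak{so}_{4g}$ exchanges the two half-spin representations. So every element of $G_D$ is the product of an element of $G_D^\circ$ and a scalar. By self-duality the scalar is $\pm1$, and $-1$ lies in the image of $\Spin_{4g}$.
\end{proof}

\section{A Tannakian characterization of Prym varieties}\label{sec:criterion}

In this section $g\geq6$ and $D$ is a spin divisor. Let $U$ be the standard representation of $\mathfrak{so}_{4g}$, with weights $\pm\epsilon_1,\dots,\pm\epsilon_{2g}$. The weights of $\omega_D$ are the $\frac12\sum\pm\epsilon_i$ with an even number of minus signs. The group $G_D$ does not act on $U$, but it acts on $\Sym^2U$ and $\Alt^2U$. Let $Q$ be the simple perverse sheaf corresponding to the irreducible representation $\Sym^2U/\CC$, and let $Z$ be its support.

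\subsection{Finding the curve}

\begin{lemma}\label{lem:Z}
We have $\dim Z\leq2$.
\end{lemma}
\begin{proof}
After conjugation, the numbers $h_i=\epsilon_i(h)$ satisfy $h_1\geq\dots\geq h_{2g-1}\geq|h_{2g}|$. By Lemma \ref{lem:basic}(iii) we have $\sum h_i=g$. Subtracting $\epsilon_{2g-1}+\epsilon_{2g}$ from the highest weight gives a weight, so $r(\omega_D)=1$ forces $h_{2g-1}+h_{2g}\geq1$. Each of the $g$ sums $h_{2k-1}+h_{2k}$ is then at least $1$, hence equal to $1$. It follows that all $h_i$ equal $\frac12$. So $\Sym^2U/\CC$ has level $2$, and Proposition \ref{prop:level} applies.
\end{proof}

Apply Theorem \ref{thm:micro} to $\Sq_D$. Choose $n\geq 1$ with $n\Gamma$ torsion free, and put
\[ x_i:=n\,z(2\epsilon_i)\in n\Gamma\,,\qquad \Lambda:=\sum_{i=1}^{2g}\big([x_i]+[-x_i]\big)\,. \]
The element $\Lambda$ equals $[n]_*(\cc(\Sym^2U)-\cc(\Alt^2U))$, so it is an effective clean Lagrangian cycle. Call $\sum\pm x_i$ an \emph{even} or an \emph{odd} sum according to its number of minus signs. Let $\Sigma^+$ and $\Sigma^-$ be the formal sums of all even and all odd sums. Then
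\begin{equation}\label{eq:cycles}
[2n]_*\cc(Q)=\Sym^2\Lambda-[0]\,,\qquad [4n]_*\cc(\Sq_D)=\Sigma^+\,.
\end{equation}
By the first equation, the irreducible variety $Z':=[2n]Z$ contains every sum of two points of $\Lambda$. By the second and Lemma \ref{lem:basic}(i), the following hold.
\begin{enumerate}[(a)]
\item Some even sum has dimension $g-1$, and none has dimension $g-2$.
\item If an even sum has dimension $g-1$, then no even sum with a different choice of signs differs from it by a constant.
\end{enumerate}

\begin{lemma}
We have $\dim x_i\leq1$ for all $i$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:Z}, the matrices $dx_i$ and $dx_i\pm dx_j$ have rank at most $2$. The $3\times3$ minors of $s\,dx_i+t\,dx_j$ are thus binary cubic forms with four zeros, so they vanish. Suppose that $dx_1$ has rank $2$. Differentiating the minors of $dx_1+t\,dx_j$ at $t=0$, we see that each $dx_j$ maps the kernel of $dx_1$ into the image of $dx_1$. The kernel has codimension $2$ and the image has dimension $2$. So every linear combination of the $dx_j$ has rank at most $4<g-1$, contradicting (a).
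\end{proof}

\begin{lemma}\label{lem:Y}
Exactly one curve $Y$ has its conormal variety in $\Lambda$. It satisfies $Y=-Y$, generates $A$ and has trivial stabilizer, and $Z'=Y+Y$ is a clean surface. If $a,b,a',b'$ are points of $\Lambda$ and $a+b=a'+b'$ has dimension $2$, then $\{a,b\}=\{a',b'\}$.
\end{lemma}
\begin{proof}
By (a), two of the $x_i$ are nonconstant with different tangent lines. Their sum has dimension $2$, so $Z'$ is the sum of two curves occurring in $\Lambda$. The surface $Z'$ contains $0$ and all the $2x_i$, and some $\sum\pm x_i$ is a generic point of the ample divisor $[4n]D$. Hence $Z'$ generates $A$. One of the two curves, say $Y$, therefore generates an abelian subvariety of dimension at least $3$.

Let $Y'$ be any curve occurring in $\Lambda$. It is clean, so it is not a translate of an elliptic curve. We claim that the surface $Y+Y'$ is clean. It is not a translate of an abelian surface, by the choice of $Y$. If it were invariant under an elliptic curve $E$, then the images of $Y$ and $Y'$ in $A/E$ would be two curves whose sum is a curve. The image of $Y$ would then be a translate of an elliptic curve, again contradicting the choice of $Y$.

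A point of $\Lambda_{Y+Y'}$ can be written $a+b$ with $(a,b)$ generic in $Y\times Y'$. Then $\xi$ annihilates the tangent lines at $a$ and $b$, so these are points of $\Lambda_Y$ and $\Lambda_{Y'}$. It follows that $Y+Y'=Z'$. Taking $Y'=Y$ shows that $Y$ generates $A$. A translation stabilizing $Y$ is torsion and is a difference of two points of $\Lambda_Y$. It lies in $n\Gamma$, so it is zero.

Now let $a,b,a'$ be points of $\Lambda_Y$ and $b'$ a point of $\Lambda$, such that $a+b=a'+b'$ has dimension $2$. Then $(a,b)$ is generic in $Y\times Y$. Differentiating gives an identity of rank $2$ tensors
\[ v_a^2+v_b^2=v_{a'}^2+v_{b'}^2\,. \]
So $v_{a'}$ lies on the line through $v_a$ and $v_b$ in $\PP T_0A$. This line is a general secant of the Gauss image of $Y$, which is a nondegenerate curve in $\PP^{g-1}$. By the trisecant lemma we may assume, after exchanging $a$ and $b$, that $v_{a'}^2=\lambda v_a^2$. Since $(1-\lambda)v_a^2+v_b^2$ has rank one, $\lambda=1$. Thus $a'-a$ is constant. It stabilizes $Y$, so $a'=a$ and $b'=b$.

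Finally, for any $Y'$ as above, write a point of $\Lambda_{Y+Y}=\Lambda_{Y+Y'}$ in both ways. What we have just shown gives $Y'=Y$. As $\Lambda$ is symmetric, $Y=-Y$.
\end{proof}

\begin{lemma}\label{lem:mult}
$\Lambda_Y$ has multiplicity one in $\Lambda$, and $\deg\Lambda_Y\geq 4g-2$.
\end{lemma}
\begin{proof}
Let $c$ be the number of constant $x_i$. If $c\geq2$, changing the signs of two of them contradicts (b). So $c\leq1$.

Let $m$ be the multiplicity and $2k=\deg\Lambda_Y$, so that $mk=2g-c$. By (a), the $k$ tangent lines span at least $g-1$ dimensions, so $k\geq g-1$. If $m>1$, then $m=2$, $c=0$ and $k=g$, and we may assume that $x_{g+j}=\pm x_j$ for $j\leq g$.

Take an even sum of dimension $g-1$. In it, no two terms $x_j$ and $x_{g+j}$ cancel, since changing both signs would contradict (b). So it equals $2\sum_{j\leq g}\pm x_j$. Choose $g-2$ indices $j\leq g$ with independent tangent lines, and change one sign in each of the two remaining pairs. The result is an even sum of dimension $g-2$, contradicting (a).
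\end{proof}

Let $y:N\to Y$ be the normalization, and let $\sigma$ be the involution of $N$ with $y\circ\sigma=-y$.

\begin{lemma}
There is a morphism $u:N\to A$ such that $2n\,u-y$ is constant.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:Y} and \ref{lem:mult}, every point of dimension $2$ of $\Sym^2\Lambda$ has multiplicity one. The surface $Z$ is clean because $Z'$ is, so $\Lambda_Z$ occurs in $\cc(Q)$. Moreover $[2n]_*\Lambda_Z=\deg(Z\to Z')\,\Lambda_{Z'}$. By \eqref{eq:cycles}, the map $Z\to Z'$ is therefore birational.

So the sum map $N\times N\to Z'$ lifts to a rational map $w:N\times N\to Z\subset A$. This is a morphism, and $2n\,w(p,q)=y(p)+y(q)$. Take $u=w(-,q_0)$ for any $q_0\in N$.
\end{proof}

\subsection{The class of the curve}

\begin{lemma}\label{lem:class}
We have $u_*[N]=2\vartheta$.
\end{lemma}
\begin{proof}
As $Y$ generates $A$, the variety $\PP\Lambda_Y$ is finite over $\PP T^\vee_0A$. Put
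\[ \Sigma=\Sigma^++\Sigma^-=\prod_i\big([x_i]+[-x_i]\big),\qquad \Delta=\Sigma^+-\Sigma^-=\prod_i\big([x_i]-[-x_i]\big). \]
Both $\Sigma$ and $\Sigma^+$ are Galois invariant, and their points are points of $\Lambda^{2g}$. So $c_M$ is multiplicative on all these cycles. In the group ring we have
\[ \Sigma\cdot\Delta=[2]_*\Delta\,,\qquad \Sigma^2=\sum_k\Alt^k([2]_*\Lambda)\,. \]
If the lowest nonzero component of $c_M(\Delta)$ lay in $\HH_{2j}$, the first identity would give $2^{2g}=2^{2j}$. This is impossible for $j<g$, so $c_M(\Delta)=0$.

By Lemma \ref{lem:mult} we have $c_M([2]_*\Lambda)=4g+4[Y]$. The second identity and \eqref{eq:series} at $x=1$ give $c_M(\Sigma)^2=2^{4g}\exp[Y]$. Hence $c_M(\Sigma^+)=2^{2g-1}\exp([Y]/2)$. Put $\beta=u_*[N]=[Y]/4n^2$. Then \eqref{eq:cycles} gives
\[ c_M(\cc(\Sq_D))=2^{2g-1}\exp(\beta/8)\,. \]
The component of the left side in $\HH_{2g-2}$ is $[D]=2\theta$. So $\beta^{g-1}/(g-1)!=2^{g-1}\theta$.

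Regard $\beta$ and $\vartheta$ as positive definite Hermitian forms on $T_0^\vee A$, and let $b_1,\dots,b_g>0$ be the eigenvalues of $\beta$ with respect to $\vartheta$. The last equation says that $\prod_{j\neq i}b_j=2^{g-1}$ for every $i$. So all $b_i$ equal $2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
We conclude as in \cite{Wel87}. Let $f:JN\to A$ be the surjection induced by $u$, and $j:A\to JN$ its adjoint for the principal polarizations. Lemma \ref{lem:class} means that $fj=2$, or equivalently $j^*\Theta_N\equiv2\Theta$ \cite[Sec.~12.2]{BL04}. Then $\tau=1-jf$ is a self-adjoint involution of $JN$, so it preserves the polarization. It satisfies $f\tau=-f$. By the Torelli theorem, $\tau=\pm\iota_*$ for an automorphism $\iota$ of $N$.

An automorphism $\iota'$ of $N$ with $f\iota'_*=f$ induces a translation of $Y$, so it is trivial by Lemma \ref{lem:Y}. If $\tau=-\iota_*$, this shows that $\iota$ is trivial. Then $jf=2$ and $N$ has genus $g$. But Lemma \ref{lem:mult} gives
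\begin{equation}\label{eq:genus}
2g(N)-2\geq\deg\Lambda_Y\geq4g-2\,.
\end{equation}
So $\tau=\iota_*$. As $f\sigma_*=-f$, the same remark gives $\iota=\sigma$.

Hence $jf=1-\sigma_*$, and $j$ is an isogeny from $A$ onto the Prym variety $P$ of $N\to N/\sigma$. In particular $\dim P=g$. If $\sigma$ has $2k$ fixed points, the Hurwitz formula gives $2g(N)-2=4g-2k$. By \eqref{eq:genus} we get $k\leq1$. In this case $\Theta_N|_P\equiv2\Xi$ for the principal Prym polarization $\Xi$ \cite{Mum74}. Thus $j^*\Xi\equiv\Theta$, and $j$ is an isomorphism of ppav's. \qed

\section{The spin divisors of a double cover}\label{sec:prym}

\subsection{Notation and the Gauss map}
We keep the hypotheses of Theorem \ref{thm:prym}. Let $\sigma$ be the covering involution, and put $u(p)=\BO(p-\sigma p)$. We have $T_0^\vee P=\HH^0(C,\omega_C\otimes\eta)$ and $\tilde\Theta|_P\equiv2\Xi$, and tensoring by $u(p)$ exchanges $P_\eta^+$ and $P_\eta^-$ \cite{Mum74}. Let
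\[ p_1,\ \sigma p_1,\ \dots,\ p_{2g},\ \sigma p_{2g} \]
be the zeros on $\tC$ of the generic form $\xi$. The Galois group of $K$ acts on them by signed permutations.

\begin{lemma}\label{lem:D}
The divisors $D^\pm$ are normal and have trivial stabilizer. The points of $\Lambda_{D^+}$ and $\Lambda_{D^-}$ are the $2^{2g}$ line bundles $\BO(q_1+\dots+q_{2g})$ with $q_i\in\{p_i,\sigma p_i\}$. The $u(p_i)$ are linearly independent over $\ZZ$ modulo constants.
\end{lemma}
\begin{proof}
We argue as in \cite{Bea82}. All but finitely many pairs of distinct points of $C$ impose independent conditions on $|\omega_C\otimes\eta|$, and $\tC\times\tC$ is irreducible. So the Galois group is transitive on the ordered pairs of zeros with distinct images in $C$. In other words, it is transitive on the roots $\pm\epsilon_i\pm\epsilon_j$. A general tangent hyperplane of the Prym-canonical curve provides a reflection in one of these roots. Hence the Galois group contains the Weyl group of $\mathfrak{so}_{4g}$. The latter acts irreducibly on $\QQ^{2g}$ and $u$ is not constant, which gives the last assertion.

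The scheme $S=\{d\in\tC^{(2g)}\mid\pi_*d\in|\omega_C\otimes\eta|\}$ is finite and flat over $|\omega_C\otimes\eta|\simeq\PP^{g-1}$. By the above it has at most two irreducible components. It maps onto $D^+\sqcup D^-$, with fibre $|M|$ over $M$. It follows that $D^\pm$ are irreducible divisors, each dominated by one component of $S$. The positive dimensional fibres fill a subset of dimension at most $g-2$. So the locus where $h^0(M)\geq2$ has dimension at most $g-3$.

Let $M=\BO(d)$ with $h^0(M)=1$. Then $\tilde\Theta$ is smooth at $M$, and its conormal line is spanned by the unique $1$-form vanishing on $d$. This is the anti-invariant form with divisor $d+\sigma d$, and it is nonzero on $T_0P$. So the scheme $D^\pm$ is smooth at $M$, with conormal direction $\pi_*d$. Serre's criterion gives normality, and the description of the points follows.

Two distinct points of $\Lambda_{D^\pm}$ differ by a nonempty sum $\sum_{i\in I}\pm u(p_i)$, which is not constant. So the stabilizer is trivial.
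\end{proof}

From now on we use base points to identify $P_\eta^\pm$, and the translate of $P$ containing $u(\tC)$, with $P$. We do this compatibly with tensor products, and so that $D:=D^+$ is the given member of $|2\Xi|$. The case of $D^-$ is symmetric.

\subsection{The Abel--Prym curve}

\begin{lemma}\label{lem:curve}
Let $\mathbb{M}$ be a rank one local system on $\tC$ with monodromy $\pm1$. Put $\delta=u_*\mathbb{M}[1]$ and $U=\omega(\delta)$. Then $\dim U=4g$, and the derived Lie algebra of the Tannaka group of $\delta$ is $\mathfrak{sl}(U)$, $\mathfrak{sp}(U)$ or $\mathfrak{so}(U)$.
\end{lemma}
\begin{proof}
The dimension is $2g(\tC)-2=4g$. We first study the sum map. Suppose that $u(p)+u(q)=u(p')+u(q')$. Then $e=p+q+\sigma p'+\sigma q'$ is linearly equivalent to $\sigma e$. If $e=\sigma e$, then either $p+q=p'+q'$, or $q=\sigma p$ and $q'=\sigma p'$.

If $e\neq\sigma e$, then $\BO(e)=\pi^*L$ where $L$ and $L\otimes\eta$ are both effective of degree $2$. By Riemann--Roch, every member of $|L|$ or $|L\otimes\eta|$ imposes only one condition on $|\omega_C\otimes\eta|$. There are finitely many such divisors. So there are finitely many such $L$, and each of the two systems consists of a single divisor. These two divisors are disjoint, since otherwise $\eta=\BO(a-b)$ and $a$ is a base point of $|\omega_C\otimes\eta|$. Thus $e$ is the member through $p$ of one of finitely many base point free pencils.

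The sum map $\tC\times\tC\to P$ therefore has degree $2$ onto its image, and it contracts only the irreducible curve $\{(p,\sigma p)\}$. By the decomposition theorem, $\delta*\delta$ is the sum of the intersection complex of a rank two local system and of a skyscraper sheaf of length at most one.

We conclude by Larsen's alternative \cite{Kat04}. If the skyscraper is zero, then $\Sym^2U$ and $\Alt^2U$ are irreducible. The representations $U\otimes U$ and $U\otimes U^\vee$ have commutants of the same dimension, so $\mathfrak{sl}(U)$ is irreducible. Otherwise the group preserves a symplectic or orthogonal form up to scalars. Then the other square, which is $\mathfrak{sp}(U)$ or $\mathfrak{so}(U)$ up to a character, is irreducible.

In each case the Lie algebra modulo scalars is a subrepresentation of this irreducible representation. It is nonzero, because by Theorem \ref{thm:micro} and Lemma \ref{lem:D} the weights of $U$ are not all equal.
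\end{proof}

\subsection{Clifford multiplication}

\begin{lemma}\label{lem:clifford}
There are rank one local systems $\mathbb{M}$ on $\tC$ and $\mathbb{T}$ on the smooth locus of $D^-$, both with monodromy $\pm1$, such that $\Sq_D$ is a direct summand of $\delta*\mathrm{IC}(\mathbb{T})$, where $\delta=u_*\mathbb{M}[1]$. For this $\mathbb{M}$, the representation $U^\vee\otimes\omega_D$ of the Tannaka group of $\delta\oplus\Sq_D$ is reducible.
\end{lemma}
\begin{proof}
The smooth locus $D^-_{\mathrm{sm}}$ is the locus where $h^0=1$. Since $D^-$ is ample, the map
\[ \phi:\tC\times D^-_{\mathrm{sm}}\to P_\eta^+\,,\qquad (p,M)\mapsto M(p-\sigma p) \]
is dominant, hence generically finite.

Let $M=\BO(d)\in D^-_{\mathrm{sm}}$, so that $\omega_{\tC}\otimes M^{-1}=\BO(\sigma d)$. By Riemann's theorem \cite[Ch.~II, \S3]{Mum83}, the pullback of $\tilde\Theta$ under $(p,q)\mapsto M(p-q)$ is the sum of the diagonal, of $\sigma d\times\tC$ and of $\tC\times d$. The graph of $\sigma$ misses the diagonal. Restricting to it, we find
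\[ \phi^*D\,|_{\tC\times\{M\}}=2\,\sigma d\,. \]
So all components of $\phi^*D$ have even multiplicity, and $\phi^*\mathbb{L}_D$ extends to a local system on $\tC\times D^-_{\mathrm{sm}}$. Having rank one, it is of the form $\mathbb{M}\boxtimes\mathbb{T}$.

On a dense open subset of $P_\eta^+$, the semisimple complex $\delta*\mathrm{IC}(\mathbb{T})$ equals $\phi_*\phi^*\mathbb{L}_D[g]$. This contains $\mathbb{L}_D[g]$, which proves the first assertion.

By duality we get a nonzero morphism $\delta^\vee*\Sq_D\to\mathrm{IC}(\mathbb{T})$. If $U^\vee\otimes\omega_D$ were irreducible, it would be an isomorphism. Take a point $M=\BO(q_1+\dots+q_{2g})$ of $\Lambda_{D^-}$. It has multiplicity one in $\cc(\mathrm{IC}(\mathbb{T}))$. But for each $i$ it is the sum of the point $-u(\sigma q_i)$ of $\cc(\delta^\vee)$ and the point $M(\sigma q_i-q_i)$ of $\Lambda_D$. So its multiplicity in $\cc(\delta^\vee*\Sq_D)$ is at least $2g$, a contradiction.
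\end{proof}

\subsection{Proof of Theorems \ref{thm:prym} and \ref{thm:locus}}
By Lemma \ref{lem:D}, the divisor $D$ is admissible. Take $\delta$ as in Lemma \ref{lem:clifford}. Write the derived Lie algebra of the Tannaka group of $\delta\oplus\Sq_D$ as $\fg_1\oplus\fg_2$, where $\fg_2$ is the kernel of the action on $U$. By Lemma \ref{lem:curve}, $\fg_1$ is $\mathfrak{sl}_{4g}$, $\mathfrak{sp}_{4g}$ or $\mathfrak{so}_{4g}$. By Lemma \ref{lem:basic}(ii), $\omega_D=W_1\otimes W_2$ with $W_i$ an irreducible representation of $\fg_i$. If $W_1$ were trivial, $U^\vee\otimes\omega_D$ would be irreducible. So $W_1$ is nontrivial. Lemma \ref{lem:basic}(iii) gives
\[ r(W_1)=r(W_2)=1\,,\qquad \ell(W_1)+\ell(W_2)=g\,. \]

Both Hodge numbers of $U=\HH^1(\tC,\mathbb{M}\otimes\chi)$ equal $2g$. So $h$ acts on $U$ with eigenvalues $\pm\frac12$, each of multiplicity $2g$. For a choice of positive roots making $h$ dominant, exactly one simple root of $\fg_1$ is nonzero on $h$. Let $\varpi$ be the corresponding fundamental weight. As $r(W_1)=1$, the highest weight of $W_1$ is $k\varpi$ for some $k\geq1$.

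For $\mathfrak{sl}_{4g}$ and $\mathfrak{sp}_{4g}$, the weight $\varpi$ is the highest weight of $\Alt^{2g}U$. Then $\ell(W_1)=2gk>g$, which is impossible. So $\fg_1=\mathfrak{so}_{4g}$, the weight $\varpi$ is a half-spin weight, and $\ell(W_1)=gk$. It follows that $k=1$ and $\ell(W_2)=0$, whence $\dim W_2=r(W_2)=1$. Since $\mathrm{Lie}\,G_D$ is semisimple, \eqref{eq:spin} holds. This proves Theorem \ref{thm:prym}.

If $\omega_C\otimes\eta$ is not very ample, then $\eta=\BO(a+b-c-d)$, and $2a+2b\sim2c+2d$ shows that $C$ has gonality at most $4$. So the hypothesis of Theorem \ref{thm:prym} holds for a general curve of genus $g+1\geq7$. This gives one inclusion in Theorem \ref{thm:locus}, and Theorem \ref{thm:criterion} gives the other. \qed

\section{Proof of Theorem \ref{thm:big}}\label{sec:big}

Let $(A,\Theta)$ and $D$ be as in the theorem. In particular $A$ is simple. By (T2) we may replace $\Sq_D$ by some $[n]_*\Sq_D$ whose Tannaka group $G$ is connected. This does not change $\fg$, $\omega_D$ or the Hodge numbers. Since $[D]=2\theta$ and $[D]^2=4\theta^2$, Lemma \ref{lem:basic}(i) shows that the Chern--Mather class of this sheaf has components
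\begin{equation}\label{eq:top}
c_{g-1}=2\,\frac{(n^2\vartheta)^{g-1}}{(g-1)!}\,,\qquad c_{g-2}=8\,\frac{(n^2\vartheta)^{g-2}}{(g-2)!}\,.
\end{equation}

\subsection{Chern characters of the Hodge bundles}
We need an inequality for Hodge numbers which is valid for all representations of $\fg$, including those on which $G$ does not act. For this we let $\chi$ vary.

Identify $\Pic^0(A)$ with the unitary characters. By (T1), those which define a fibre functor form the complement $B$ of a finite set. The Hodge pieces of these functors are vector bundles on $B$, namely the Fourier--Mukai transforms of the graded pieces of the de Rham complexes. They are compatible with tensor products. So they define a principal bundle on $B$ under the centralizer $L\subset G$ of $h$.

Let $W$ be a representation of $\fg$, and $W^p$ the eigenspace of $h$ for the eigenvalue $p$. Symmetric polynomials in the weights of $W^p$ are invariant under the Weyl group of $L$, so they define rational characteristic classes on $B$. In particular $W^p$ has Chern classes, which vanish in degrees above $\dim W^p$, and a Chern character. For $j<g$, the cohomological Fourier transform identifies $\HH^{2j}(B,\QQ)$ with $\HH_{2j}(A,\QQ)$, and it turns the cup product into the Pontryagin product. We write
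\[ \gamma^p(W)=\sum_{j<g}\gamma^p_j(W)\in\HH_{<g} \]
for the Chern character of $W^p$ under this identification.

\begin{lemma}\label{lem:gamma}
For every representation $W$ of $\fg$ and every $j<g$, we have $\gamma_j^p(W)\in\QQ\vartheta^j$ and
\begin{equation}\label{eq:moments}
\sum_pp^i\,\gamma^p_j(W)=0\qquad\text{for }0\leq i<j\,.
\end{equation}
The classes $c_j(W):=\sum_pp^j\gamma_j^p(W)/j!$ define a ring homomorphism from the representation ring of $\fg$ to $\HH_{<g}$, with $c_j(\Psi^kW)=k^{2j}c_j(W)$. On representations of $G$ it equals $c_M\circ\cc$.
\end{lemma}
\begin{proof}
Put $\kappa(W)=\sum_pe^{pt}\gamma^p(W)$. Suppose first that $W$ is an irreducible representation of $G$. In this case \eqref{eq:moments} is a known divisibility property of Hirzebruch classes \cite{Schu11}, and we recall the argument. Let $\mathscr{M}=\bigoplus_{k\geq0}\mathscr{M}_k$ be the associated graded module of the Hodge module, with $\mathscr{M}_0=\FF$. The graded de Rham complex is the Koszul complex of $\mathscr{M}$. If $p_0$ is the top eigenvalue, we therefore have
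\[ \kappa(W)=e^{p_0t}\,(1-x)^g\sum_k\mathrm{ch}(\mathscr{M}_k)\,x^k\quad\text{at }x=e^{-t}\,. \]
As $A$ is simple, the sheaf on $A\times\PP T_0^\vee A$ defined by $\mathscr{M}$ has cycle $\PP\cc(W)$, of dimension $g-1$. By Riemann--Roch, for large $k$ the component of $\mathrm{ch}(\mathscr{M}_k)$ in $\HH_{2j}$ is a polynomial in $k$ of the form
\[ c_{M,j}(\cc(W))\,\frac{k^{g-1-j}}{(g-1-j)!}+\text{lower terms}\,. \]
So the component of $\kappa(W)$ in $\HH_{2j}$ is $c_{M,j}(\cc(W))\,t^j+O(t^{j+1})$. Its coefficients are Hodge classes, so they lie in $\QQ\vartheta^j$.

In general, $\kappa(W)$ is the image of the character $\sum_\mu e^\mu$ of $W$ under a graded ring homomorphism from the Weyl invariant polynomials to $\HH_{<g}[t]$. Here $t$ and $\HH_2$ have degree one. The homogeneous parts of the characters of $G$ span all invariant polynomials. By the first case, the image of the homomorphism lies in the span of the $t^i\vartheta^j$ with $i\geq j$. This gives the first two assertions for every $W$. The terms with $i>j$ form an ideal in this span, and $\sum_j c_j(W)t^j$ is the class of $\kappa(W)$ modulo that ideal. This gives the rest.
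\end{proof}

Let $s(W)+1$ be the number of distinct eigenvalues of $h$ on $W$. If $W$ is irreducible, they differ by integers, so $s(W)\leq\ell(W)$.

\begin{lemma}\label{lem:rs}
Let $W$ be a representation of $\fg$.
\begin{enumerate}[\rm(i)]
\item $\gamma^p_j(W)=0$ for $s(W)<j<g$.
\item If $\dim W^p+s(W)<g$, then $\gamma_j^p(W)=0$ for $0<j<g$.
\item If $W$ is irreducible and nontrivial, then $r(W)+s(W)\geq g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:moments} and the Vandermonde determinant.

For (ii), let $k=\dim W^p$. The Chern classes of $W^p$ are multiples of powers of $\vartheta$. So there are $a_1,\dots,a_k\in\CC$ with $\gamma^p_j(W)=\sum_ia_i^j\,\vartheta^j/j!$. By (i), $k$ consecutive power sums of the $a_i$ vanish. Hence all $a_i$ are zero.

For (iii), suppose that $r(W)+s(W)<g$, and choose $k\geq 1$ such that $G$ acts on $W^{\otimes k}$. By (ii), the top eigenspace of $W^{\otimes k}$ has constant Chern character. This Chern character is that of a sheaf $\FF$ on $A$, the sum of the first Hodge pieces of those simple constituents which reach the top eigenvalue. So $\mathrm{ch}(\FF)$ has no component in $\HH_{2j}$ for $0<j<g$.

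The sheaf $\FF$ is $M$-regular. Its support has dimension $d>0$, since the Cartan component of $W^{\otimes k}$ is not a skyscraper sheaf. If $d<g$, the component of $\mathrm{ch}(\FF)$ in $\HH_{2d}$ is nonzero. If $d=g$, then $c_1(\FF)\neq0$ because $M$-regular sheaves are ample \cite{Deb06}. Both cases give a contradiction.
\end{proof}

\subsection{The classification}
Choose positive roots so that $h$ is dominant. Since $r(\omega_D)=1$, the highest weight of $\omega_D$ is a sum of fundamental weights which all have $r=1$. By Lemma \ref{lem:rs}(iii), each of them has level at least $g-1$. The level is additive in the highest weight, and $\ell(\omega_D)=g$. So $\omega_D$ is a fundamental representation, and $\fg$ is simple.

Every nontrivial irreducible representation has dimension at least $r+s\geq g>248$. So $\fg$ is classical. Let $U$ be its standard representation and $s=s(U)$. If $\omega_D$ is $U$ or $U^\vee$, self-duality gives the first alternative of the theorem. Two cases remain.

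\medskip
\noindent\textbf{Wedge powers.} Suppose that $\omega_D$ has the highest weight of $\Alt^kU$, with $2\leq k\leq N/2$, where $N=\dim U$. If $\fg=\mathfrak{sl}(U)$, then $k=N/2$ by self-duality. Let $h_1\geq\dots\geq h_N$ be the eigenvalues of $h$ on $U$. Then $h_k>h_{k+1}$ and
\[ g=\sum_{i\leq k}(h_i-h_{N+1-i})\,. \]
The first two terms give $g\geq2s-2$. Both $r(U)$ and $r(U^\vee)$ lie between $g-s$ and $k$, so we also have $g\geq(g-s)s$. These two inequalities force $s=1$.

Hence $k=r(U)=N/2$. Since $k\geq g-1$ and $k$ divides $g$, we get $k=g$. So $\omega_D$ is $\Alt^gU$ for $\mathfrak{sl}_{2g}$, or $\Alt^gU/\Alt^{g-2}U$ for $\mathfrak{sp}_{2g}$.

By Lemma \ref{lem:rs}(i), $c_j(U)=0$ for $j\geq2$. Write $c_1(U)=an^2\vartheta$. By Lemma \ref{lem:gamma}, formula \eqref{eq:series} applies to $U$. Comparing with \eqref{eq:top} in degree $g-1$ gives $2a^{g-1}=2$. In degree $g-2$ it gives $6a^{g-2}=8$ for $\mathfrak{sl}_{2g}$ and $5a^{g-2}=8$ for $\mathfrak{sp}_{2g}$. So this case does not occur.

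\medskip
\noindent\textbf{Spin representations.} Suppose that $\fg=\mathfrak{so}(U)$ has rank $k$ and that $\omega_D$ has highest weight $\frac12\sum\epsilon_i$. The numbers $h_i=\epsilon_i(h)$ satisfy $h_1\geq\dots\geq h_{k-1}\geq|h_k|$, and they all lie in $\ZZ$ or all in $\frac12+\ZZ$. Self-duality and Lemma \ref{lem:basic}(iii) give
\[ \sum_i h_i=g\,,\qquad h_{k-1}+h_k\geq1\,. \]
The numbers $h_1,\dots,h_{k-2}$ are positive and take at least $s/2-2$ distinct values. Their sum is less than $g$, so $s\leq4+\sqrt{8g}<g/2$. Since $s\leq2h_1$, we also have
\[ g\geq(r(U)-2)\,h_1\geq(g-s-2)\,h_1\geq(g-s-2)\,s/2\,. \]
This forces $s\leq2$, and then $h_1\leq1$. If $h_1=\frac12$, then $\dim U$ is even, all $h_i$ equal $\frac12$, and $k=2g$. So $D$ is a spin divisor, and Theorem \ref{thm:criterion} applies.

It remains to exclude $h_1=1$. In this case $k\leq g+1$, and the eigenvalues $1,0,-1$ on $U$ have multiplicities $g,e,g$ with $e\leq2$. Lemma \ref{lem:rs}(ii) gives $\gamma_2^0(U)=0$, and then \eqref{eq:moments} gives $\gamma_2^{\pm1}(U)=0$. Together with Lemma \ref{lem:rs}(i), this shows that $c_j(U)=0$ for $j\geq2$.

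Define $x_1,\dots,x_k$ and $\Lambda$ as in Section \ref{sec:criterion}. The effective cycle $\Lambda$ is a pushforward of $\cc(\Psi^2U)$, so $c_{M,j}(\Lambda)=0$ for $j\geq2$. Thus $dx_i=v_i^2$ for vectors $v_i$, possibly zero. As $D$ is a divisor, $g-1$ of the $v_i$ are independent, and there are at most two others. So we can choose two of the independent ones, say $v_1$ and $v_2$, whose span contains no other nonzero $v_i$. Then $x_1+x_2$ has dimension $2$, and exactly one weight of $\Sym^2U/\CC$, counted with multiplicity, corresponds to it.

Let $Q$ be the simple perverse sheaf attached to $\Sym^2U/\CC$. Its level is $4$, so its support is a proper subvariety of the simple abelian variety $A$, hence clean. All points of $\cc(Q)$ have dimension at most $2$, and one of dimension $2$ has multiplicity one. So $Q$ has generic rank one on a surface. By Proposition \ref{prop:level} its level is $2$, a contradiction. \qed

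\begin{thebibliography}{JKLM}
\small
\bibitem[Bea77]{Bea77} A. Beauville, Prym varieties and the Schottky problem, Invent. Math. 41 (1977).
\bibitem[Bea82]{Bea82} A. Beauville, Sous-vari\'et\'es sp\'eciales des vari\'et\'es de Prym, Compositio Math. 45 (1982).
\bibitem[BL04]{BL04} C. Birkenhake, H. Lange, Complex abelian varieties, 2nd ed., Springer, 2004.
\bibitem[Che26]{Che26} Y. Chen, Generic vanishing subschemes of codimension three, arXiv:2609.15391.
\bibitem[Deb90]{Deb90} O. Debarre, Vari\'et\'es de Prym et ensembles d'Andreotti et Mayer, Duke Math. J. 60 (1990).
\bibitem[Deb06]{Deb06} O. Debarre, On coverings of simple abelian varieties, Bull. Soc. Math. France 134 (2006).
\bibitem[EL97]{EL97} L. Ein, R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997).
\bibitem[GK10]{GK10} S. Grushevsky, I. Krichever, Integrable discrete Schr\"odinger equations and a characterization of Prym varieties by a pair of quadrisecants, Duke Math. J. 152 (2010).
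\bibitem[JKLM]{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn, M. Maculan, The monodromy of families of subvarieties on abelian varieties, Duke Math. J. 174 (2025).
\bibitem[Kan96]{Kan96} V. Kanev, Special line bundles on curves with involution, Math. Z. 222 (1996).
\bibitem[Kat04]{Kat04} N. Katz, Larsen's alternative, moments, and the monodromy of Lefschetz pencils, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Kr\"a21]{Kra21} T. Kr\"amer, Characteristic cycles and the microlocal geometry of the Gauss map, II, J. Reine Angew. Math. 774 (2021).
\bibitem[Kr\"a22]{Kra22} T. Kr\"amer, Characteristic cycles and the microlocal geometry of the Gauss map, I, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[KLM]{KLM} T. Kr\"amer, C. Lehn, M. Maculan, Exceptional Tannaka groups only arise from cubic threefolds, arXiv:2406.07401.
\bibitem[KW15a]{KW15a} T. Kr\"amer, R. Weissauer, Vanishing theorems for constructible sheaves on abelian varieties, J. Algebraic Geom. 24 (2015).
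\bibitem[KW15b]{KW15b} T. Kr\"amer, R. Weissauer, On the Tannaka group attached to the theta divisor of a generic principally polarized abelian variety, Math. Z. 281 (2015).
\bibitem[Lys06]{Lys06} S. Lysenko, Moduli of metaplectic bundles on curves and theta-sheaves, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).
\bibitem[Lys]{Lys} S. Lysenko, Geometric Waldspurger periods, Compositio Math. 144 (2008); II, Represent. Theory 24 (2020).
\bibitem[Mum74]{Mum74} D. Mumford, Prym varieties I, in: Contributions to analysis, Academic Press, 1974.
\bibitem[Mum83]{Mum83} D. Mumford, Tata lectures on theta I, Birkh\"auser, 1983.
\bibitem[PP03]{PP03} G. Pareschi, M. Popa, Regularity on abelian varieties I, J. Amer. Math. Soc. 16 (2003).
\bibitem[PPS17]{PPS17} G. Pareschi, M. Popa, C. Schnell, Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds, Geom. Topol. 21 (2017).
\bibitem[Pod25]{Pod25} C. Podelski, Singularities of theta divisors and the Tannakian Schottky problem, arXiv preprint, 2025.
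\bibitem[Sch15]{Sch15} C. Schnell, Holonomic D-modules on abelian varieties, Publ. Math. IH\'ES 121 (2015).
\bibitem[Sch\"u11]{Schu11} J. Sch\"urmann, Characteristic classes of mixed Hodge modules, in: Topology of stratified spaces, MSRI Publ. 58, 2011.
\bibitem[Wei11]{Wei11} R. Weissauer, On subvarieties of abelian varieties with degenerate Gauss mapping, arXiv preprint, 2011.
\bibitem[Wel87]{Wel87} G. Welters, Curves of twice the minimal class on principally polarized abelian varieties, Indag. Math. 49 (1987).
\end{thebibliography}

\end{document}
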